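\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newcommand{\rr}[1]{\mathbf R^{#1}}
\newcommand{\nm}[2]{\Vert #1\Vert _{#2}}
\newcommand{\sets}[2]{\{ \, #1\, ;\, #2\, \} }
\newcommand{\ep}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eabs}[1]{\langle #1\rangle}
\newcommand{\spi}{\mathsf c}
\newcommand{\mascH}{\mathscr H}
\newcommand{\mascI}{\mathscr I}
\newcommand{\mascS}{\mathscr S}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\title[Continuity, compactness and symplectic capacities]
{Continuity and compactness in the H\"ormander-Weyl calculus in terms of
symplectic capacities}
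\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize lower bounds for pseudo-differential operators with
non-negative second order symbols by the Gromov width of the sublevel sets
of the symbols. In the semi-classical case the bottom of the spectrum is
comparable, up to $O(\hbar ^{2-\ep})$, with the lowest level at which the
sublevel set contains a symplectic ball of capacity $\hbar$. No bounds on the
embedding of the ball are required, and the result fails for $\ep =0$. For
general H\"ormander classes we obtain necessary and sufficient conditions for
subellipticity, continuity and compactness, and sufficient conditions for
Schatten-von Neumann properties of every positive order.
\end{abstract}

\maketitle

\section{Introduction}\label{sec0}

The size of the inverse of a positive self-adjoint operator $B$ is usually
described on three levels:
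\begin{itemize}
\item $B^{-1}$ is continuous when the spectrum of $B$ stays away from zero;

\item it is compact when in addition the spectrum is discrete;

\item it belongs to the Schatten-von Neumann class $\mascI _p$ when the
inverted eigenvalues are $p$-summable.
\end{itemize}
If $B$ is a pseudo-differential operator, then one would like to read off
these properties from its symbol.

For whole H\"ormander classes such questions are decided by Lebesgue measure.
Buzano and Toft proved in \cite{BuTo} that
\begin{equation}\label{ClassSchatten}
\sets {a^w}{a\in S(m,g)}\subseteq \mascI _p
\quad \Longleftrightarrow \quad m\in L^p
\end{equation}
when $p\ge 1$. In \cite{To}, Toft extended the sufficiency to every $p>0$,
also for operators between the Sobolev spaces of Bony and Chemin \cite{BoCh}.

The weights in these results are $g$-continuous, and they do not see the zeros
of a symbol. For an individual symbol $b\ge 0$, Lebesgue measure is no longer
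the right invariant. For example, the sublevel sets of $|\xi |^2+x_1^2x_2^2$
on $\rr 4$ have infinite measure, but the operator has a compact inverse
(cf. \cite{Si}).

Fefferman and Phong found a substitute for symbols of second order
\cite{FePh2,Fe}. Up to errors of arbitrarily small order, they estimate the
bottom of the spectrum of $b^w$ by the smallest value of $\max _Qb$, where $Q$
runs through certain images of the unit cube under canonical transformations.
These transformations are required to satisfy bounds on their derivatives.
Related lower bounds, again with restricted families of test sets, are given in
\cite{LeNo,Ni}. The restrictions make the criterion depend on more than the
symplectic geometry of $b$. In order to remove them, one has to rule out that a
wild canonical map squeezes the cube into a thin set. Already for the harmonic
oscillator this is a form of Gromov's non-squeezing theorem \cite{Gr}.

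\medspace

In the paper we prove that the restrictions can be removed for every
non-negative second order symbol, in every dimension. The invariant which
replaces Lebesgue measure is the \emph{Gromov width}
$$
w(\Omega )=\sup \sets {\pi r^2}{\text{the open $r$-ball in $\rr {2d}$ embeds
symplectically in }\Omega }.
$$

Let $b\ge 0$ be bounded together with all derivatives, and set
\begin{equation}\label{muE}
\begin{aligned}
\mu _b(\hbar )&=\inf \operatorname{spec}b^w(x,\hbar D),
\\
E_b(s)&=\inf \sets {E>0}{w(\{ b<E\} )>s}.
\end{aligned}
\end{equation}
As a special case of Theorem \ref{thmSemi} we have
\begin{equation}\label{IntroSemi}
|\mu _b(\hbar )|+\hbar ^{2-\ep}\asymp E_b(\hbar )+\hbar ^{2-\ep},
\qquad 0<\hbar \le 1,
\end{equation}
for every $\ep \in (0,1]$. That is, the ground state energy is the level at which
the sublevel set reaches Gromov width $\hbar$. In particular, it cannot be
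changed essentially by a canonical transformation between two such symbols,
however irregular the transformation is (Corollary \ref{corInv}). Proposition
\ref{propSharp} shows that \eqref{IntroSemi} is false for $\ep =0$.

In Theorem \ref{thmContComp} we treat arbitrary H\"ormander metrics, and
characterize continuity and compactness of the embedding of the form domain of
$b^w$ into a Bony-Chemin space. For example, if $0\le b\in S^2_{1,0}$ and
$0<\delta \le 1$, then the subelliptic estimate
\begin{equation}\label{Subell}
\nm u{H^\delta}^2\le C\big ((b^wu,u)+C\nm u{L^2}^2\big ),\qquad
u\in \mascS (\rr d),
\end{equation}
holds, if and only if
\begin{equation}\label{SubellCond}
w\big (\sets {(x,\xi )}{b(x,\xi )<c\eabs \xi ^{2\delta},\ |\xi |>1/c}\big )
<\infty \quad \text{for some }c>0.
\end{equation}
A combination with \cite{To} gives Schatten-von Neumann properties of every
order $p>0$ (Corollary \ref{corSchatten}). For $p<\infty$ these conditions are
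only sufficient.

\medspace

The analysis rests on a decomposition of the symbol, given in Section
\ref{sec2}. It follows the scheme of Fefferman and Phong, with a
Calder\'on-Zygmund decomposition followed by the straightening of one
variable. We keep track of the Poisson algebra generated by the subunit
symbols. After at most $d+1$ steps we find either a large box on which the
symbol is small, or a covering by boxes on which a bracket condition holds, of
the kind studied in \cite{Ko,OlRa}.

In the latter case Kohn's commutator argument gives a lower bound for the
operator. This half of the result is in essence due to Fefferman and Phong, and
we prove it in the form which we need. The new point, in Section \ref{sec3}, is
that the \emph{same} covering bounds the Gromov width of the whole sublevel set.
Here Viterbo's spectral invariant \cite{Vi} takes the place of the quadratic
form, and displacements by subunit flows take the place of commutators. The
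pieces are added by means of the Poisson bracket inequality of Entov,
Polterovich and Zapolsky \cite{EPZ}, after sorting them into boundedly many
disjoint families as in \cite{Po}.

Finally we remark that displacement energy has been related to quantum dynamics
by Charles and Polterovich \cite{ChPo}, and that Irie \cite{Ir} has compared
the capacity of the disc cotangent bundle of a domain with its inradius. We are
not aware of earlier two-sided estimates of the spectrum by a symplectic
capacity for general non-negative symbols.

\section{Preliminaries}\label{sec1}

In this section we collect the facts that we need from the H\"ormander-Weyl
calculus and from symplectic topology. We write $A\lesssim B$ when $A\le CB$
for a constant $C$, and $A\asymp B$ when also $B\lesssim A$. Norms without
subscripts are $L^2$ norms or operator norms on $L^2$.

\subsection{H\"ormander symbol classes}\label{subsec1.1}

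Let $g$ be a Riemannian metric on $\rr {2d}$, let $g^\sigma$ be its dual with
respect to the symplectic form, and let $h=\sup (g/g^\sigma )^{1/2}$ be its
Planck's function. As in \cite{To}, $g$ is called \emph{strongly feasible} if
it is slowly varying, $h\le 1$, and
$$
g_{X'}\le Cg_X(1+g_X^\sigma (X-X'))^n
$$
for some $C$ and $n$. All weights $m$ are $g$-continuous and
$(\sigma ,g)$-temperate. We refer to \cite[Sections 18.4--18.6]{Ho} and
\cite{Le} for these notions and for the classes $S(m,g)$. The length of $da$
with respect to $g$ is denoted by $|a|_1$.

If $a_j\in S(m_j,g)$, then the Weyl product satisfies
\begin{equation}\label{Calculus}
\begin{aligned}
a_1\# a_2-a_1a_2-\tfrac 1{2i}\{ a_1,a_2\} &\in S(m_1m_2h^2,g),
\\
i(a_1\# a_2-a_2\# a_1)-\{ a_1,a_2\} &\in S(m_1m_2h^3,g),
\end{aligned}
\end{equation}
and $a^w$ is continuous on $L^2$ when $a\in S(1,g)$. The first relation and the
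continuity hold for operator-valued symbols as well.

We shall work with families of symbols and metrics. Membership in a symbol
class is then always meant to be uniform. The constants in the calculus depend
only on the semi-norms and on the structure constants of the metric
(cf. \cite{De,Le}).

Let $0<r<r'$ with $r'$ small. Then there is a locally finite partition of unity
in $S(1,g)$, supported in $g$-balls of radius $r$, such that the concentric
balls of radius $r'$ can be sorted into a bounded number of families of
pairwise disjoint balls. This follows from \cite[Lemma 18.4.4]{Ho} and its
proof, since each of the larger balls meets boundedly many of the others.

We also use Glaeser's inequality. If $f\ge 0$ and $f,f''$ are bounded on a ball
of fixed radius, then $|\nabla f|^2\lesssim f$ at the center.

\subsection{Semi-bounded symbols}

A real symbol $a$ is called \emph{semi-bounded} if $a^w\ge -C$ on $\mascS$,
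where $C$ is uniform in the family under consideration. By the Fefferman-Phong
inequality (\cite{FePh1}, \cite[Theorem 18.6.8]{Ho}, \cite{De}),
\begin{equation}\label{FP}
0\le a\in S(h^{-2},g)\quad \Longrightarrow \quad a\ \text{is semi-bounded}.
\end{equation}
Hence a symbol in $S(h^{-2},g)$ is semi-bounded if it dominates a semi-bounded
symbol in that class. The next lemma is the usual localization argument.

\begin{lemma}\label{lemLoc}
Let $a_\gamma \in S(h^{-2}/m,g)$ and $\psi _\gamma \in S(m^{1/2},g)$ be real.
Suppose that $a_\gamma ^w\ge 0$, and that the supports of $\psi _\gamma$ are
locally finite with bounded overlap. Then $\sum \psi _\gamma ^2a_\gamma$ is
semi-bounded. If $m=1$, then it suffices that the $a_\gamma$ are semi-bounded.
\end{lemma}

\begin{proof}
Regard $\psi =(\psi _\gamma )$ as an $\ell ^2$-valued symbol, and let $a$ be the
diagonal symbol with entries $a_\gamma$. Then $(\psi ^*\# a\# \psi )^w\ge 0$.
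The first order terms in the product cancel, since
$\{ \psi _\gamma ,a_\gamma \} \psi _\gamma
+\{ \psi _\gamma a_\gamma ,\psi _\gamma \} =0$. Hence
$\psi ^*\# a\# \psi -\sum \psi _\gamma ^2a_\gamma \in S(1,g)$. The last
assertion follows by considering $a_\gamma +C$.
\end{proof}

\subsection{Spectral invariants}

Let $\fy _F$ be the time-one map of a compactly supported, possibly
time-dependent, Hamiltonian $F=F_s$ on $\rr {2d}$. Viterbo's spectral invariant
is a function $\spi \ge 0$ on the group of such maps. We write
$\spi (F)=\spi (\fy _F)$. With suitable sign conventions it has the following
properties (cf. \cite{Vi,FrSc}):
\begin{enumerate}
\item[(C1)] $\spi (\fy \psi )\le \spi (\fy )+\spi (\psi )$ and
$\spi (\psi \fy \psi ^{-1})=\spi (\fy )$;

\item[(C2)] $\spi (F)\le \int _0^1\max |F_s|\, ds$;

\item[(C3)] if $F,K$ are time-independent and
$\fy _K(\supp F)\cap \supp F=\emptyset$, then $\spi (F)\le 2\max |K|$;

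\item[(C4)] if $F\ge 0$ is time-independent and $F\ge s$ on a set of Gromov
width larger than $s$, then $\spi (F)\ge s$.
\end{enumerate}
The last property comes from three standard facts: $\spi$ is monotone in $F$,
it is positive when $0\le F\neq 0$, and it is the action of a $1$-periodic
orbit. Indeed, $F$ dominates a radial function on an embedded ball whose
$1$-periodic orbits are constant and whose only critical values are $0$ and $s$.

The following is a version of the Poisson bracket inequality in \cite{EPZ}.

\begin{lemma}\label{lemSum}
If $F,F'\in C_0^\infty (\rr {2d})$ are real and $n\ge 1$ is an integer, then
$$
\spi (F+F')\le \spi (F)+n\, \spi (F'/n)+\frac 1{2n}\nm {\{ F,F'\} }{L^\infty}.
$$
\end{lemma}

\begin{proof}
Let $\alpha _s$ and $\beta _s$ be the flows of $F/n$ and $F'/n$, and set
$P=\nm {\{ F,F'\} }{L^\infty}$. The path $\alpha _s\beta _s$ is generated by
$(F+F'\circ \alpha _s^{-1})/n$, which differs from $(F+F')/n$ by at most
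$sP/n^2$. Hence $\fy _{(F+F')/n}=\alpha _1\beta _1\psi$, where
$\spi (\psi )\le P/(2n^2)$ by (C2). The $n$th power of this map is the product
of $\alpha _1^n=\fy _F$ and $n$ conjugates of $\beta _1\psi$. The result now
follows from (C1).
\end{proof}

\section{Decompositions of non-negative symbols}\label{sec2}

In this section we establish the decomposition on which both the analytic and
the symplectic estimates are based (cf. Proposition \ref{propDecomp}).

Let $N\ge 1$ be a fixed integer, and let $H\ge 1$ and $\nu \ge 1$ be parameters.
For $0\le k\le d$ we split symplectic coordinates as $X=(t,\tau ,Y)$. Here
$t,\tau \in \rr k$ are conjugate and $Y\in \rr {2(d-k)}$. The constant metric
$$
G_{k,\nu}=|dt|^2+\nu ^{-2}|d\tau |^2+(\nu H)^{-1}|dY|^2
$$
has Planck's function at most $1/\nu$. For
$\alpha =(\alpha ',\alpha '',\alpha ''')$ we set
$$
D^\alpha =\partial _t^{\alpha '}\partial _\tau ^{\alpha ''}
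(H^{1/2}\partial _Y)^{\alpha '''}
\quad \text{and}\quad [\alpha ]=|\alpha ''|+|\alpha '''|/2.
$$
On a given set we let $S^s=S(\nu ^s,G_{k,\nu})$, which means that
$|D^\alpha e|\lesssim \nu ^{s-[\alpha ]}$ for $e\in S^s$. We let $P^s$ consist
of all $e\in S^s$ such that $\partial _{t_i}^Ne\in S^0$ for $i=1,\dots ,k$. Such
symbols are polynomials in $t$, up to bounded errors. All symbols in this
section are real.

Let $0\le a\in P^2$. A symbol $q\in P^1$ is called \emph{subunit} if
$q^2\lesssim 1+a$. A symbol is called \emph{controlled} if it is a finite sum of
terms
$$
e\cdot \{ q_1,\{ q_2,\dots ,\{ q_{n-1},q_n\} \cdots \} \} ,\qquad
e\in S^0,\quad n\ge 1,
$$
with subunit $q_1,\dots ,q_n$. We have
$\{ S^{s_1},S^{s_2}\} \subseteq S^{s_1+s_2-1}$, and the constant $1$ is subunit.
Hence the controlled symbols form an $S^0$-module between $S^0$ and $S^1$. By
the Leibniz and Jacobi identities this module is closed under Poisson brackets.

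\begin{defn}\label{defBlock}
A \emph{block} for $a$, of \emph{rank} $k$ and \emph{size} $\nu$, consists of a
set $Q$ with symplectic coordinates $(t,\tau ,Y)$, in which $Q$ is a product of
compact intervals, and two functions $\chi ,\theta$ such that:
\begin{enumerate}
\item $\nu ^2\lesssim H^N$, and $0\le a\in P^2$ on $Q$;

\item $\chi ,\theta \in S^0$ have values in $[0,1]$ and are supported in the
interior of $Q$, and $\theta =1$ within $G_{k,\nu}$-distance $r$ from
$\supp \chi$, where $r\gtrsim 1$;

\item $\tau _1,\dots ,\tau _k$ are controlled on $Q$.
\end{enumerate}
The block is \emph{terminal} if $|p|\gtrsim \nu$ on $Q$ for some controlled $p$.
\end{defn}

Functions supported in $Q$ are extended by zero and quantized in the
coordinates of the block. We consider families of blocks in which all implied
constants, the numbers of terms and the lengths of the brackets are bounded.
\emph{Constants may depend on these bounds, but never on $H$, $\nu$ or the
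threshold $\nu _*$ below.}

For a terminal block we may list the brackets which occur in $p$, together with
their inner brackets. This gives $p_1,\dots ,p_M\in S^1$, with $M$ fixed, such
that
\begin{equation}\label{List}
\begin{gathered}
\max _j|p_j|\ge c_0\nu \quad \text{on }Q,\quad \text{and each $p_j$ is either
subunit,}
\\
\text{or }p_j=\{ q,p_i\} \text{ with $q$ subunit and $i<j$.}
\end{gathered}
\end{equation}

If $\rho \ge 1$ is a function and $\rho _0=\rho (X_0)$, then $Q(X_0,r)$ denotes
the cube where the \emph{normalized variables}
\begin{equation}\label{Normalized}
\big (t-t_0,\ (\tau -\tau _0)/\rho _0,\ (Y-Y_0)/(\rho _0H)^{1/2}\big )
\end{equation}
all have modulus at most $r$.

\begin{prop}\label{propDecomp}
Let $(Q,\chi ,\theta )$ be a block of rank $k$ and size $\nu$, and let
$1\le \nu _*\le \nu$. Then there is a function $\rho$ on $\rr {2d}$ with
$\nu _*\le \rho \lesssim \nu$ such that $G=G_{k,\rho (X)}$ is strongly feasible,
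and $a\le \rho ^2$ and $a\in S(\rho ^2,G)$ on $Q$. Furthermore, there are
constants $C_1,r_1,N_1$ such that one of the following is true:
\begin{enumerate}
\item there is a point $X_0$ such that $\rho (X_0)\le C_1\nu _*$, and
$\theta =1$ and $\rho \asymp \rho (X_0)$ on $Q(X_0,r_1)$;

\item there are finitely many blocks $(Q_\gamma ,\chi _\gamma ,\theta _\gamma )$
for $a$, of sizes $\nu _\gamma \ge \nu _*$, each of which is terminal or has
rank $k+1$, such that
\begin{enumerate}
\item $\theta =1$ on $Q_\gamma$, and the $Q_\gamma$ can be sorted into $N_1$
families of pairwise disjoint sets;

\item $\chi =\sum \chi _\gamma$, $\chi _\gamma ,\theta _\gamma \in S(1,G)$, and
$\rho \asymp \nu _\gamma$ on $Q_\gamma$;

\item a symbol in $S(\rho ^2,G)$ which is supported in $\supp \theta _\gamma$ is
semi-bounded in the coordinates of $Q$, if and only if it is semi-bounded in
those of $Q_\gamma$.
\end{enumerate}
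\end{enumerate}
\end{prop}

For (c) we need the following form of Egorov's theorem.

\begin{lemma}\label{lemEgorov}
Let $\varkappa$ be a symplectic map with bounded derivatives on a fixed ball
around the origin in $\rr {2(d-k)}$, with $\varkappa (0)=0$. Set
$\Lambda =\nu H$ and
$$
\kappa (t,\tau ,Y)=(t,\tau ,\Lambda ^{1/2}\varkappa (\Lambda ^{-1/2}Y)).
$$
Then there are a constant $r>0$ and a unitary operator $U$ such that
$\Vert U^*e^wU-(e\circ \kappa )^w\Vert \lesssim 1$ when $e\in S^2$ is supported
where $|Y|\le r\Lambda ^{1/2}$.
\end{lemma}

\begin{proof}
Linear symplectic maps are quantized exactly, so we may assume that
$\varkappa '(0)$ is the identity. The isotopy $s^{-1}\varkappa (s\, \cdot \, )$,
$0\le s\le 1$, is Hamiltonian near the origin. We cut off its Hamiltonian and
rescale. On the relevant set, $\kappa$ is then the time-one map of a Hamiltonian
$K_s(Y)\in S(\Lambda ,\Lambda ^{-1}|dY|^2)$.

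Let $U_s$ be the propagator of $K_s^w$, and let $e_s\in S^2$ solve
$\partial _se_s+\{ K_s,e_s\} =0$ with $e_1=e$. Then $e_0=e\circ \kappa$, and
$\partial _s(U_s^*e_s^wU_s)=U_s^*r_s^wU_s$, where $r_s$ is the remainder in the
second relation of \eqref{Calculus}. Since $K_s$ depends on $Y$ only, the Weyl
product is taken in $Y$ with $(t,\tau )$ as parameters. Hence
$r_s\in S(\Lambda \nu ^2\Lambda ^{-3},G_{k,\nu})\subseteq S^0$, and the result
follows by integration.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propDecomp}]
\emph{Step 1: the function $\rho$.} Let $\mathcal A$ be the finite set of all
$\alpha$ such that $[\alpha ]<2$ and $\alpha '_i<N$ for every $i$. On $Q$ we set
$$
\rho =\nu _*+\sum _{\alpha \in \mathcal A}|D^\alpha a|^{1/(2-[\alpha ])}.
$$
Then $\nu _*\le \rho \lesssim \nu$ and $a\le \rho ^2$. Fix $X_0\in Q$, and
regard $f=\rho _0^{-2}a$ as a function of the normalized variables. Then
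$\partial ^\alpha f=\rho _0^{[\alpha ]-2}D^\alpha a$ and
\begin{equation}\label{rhoQuot}
\frac \rho {\rho _0}=\frac {\nu _*}{\rho _0}
+\sum _{\alpha \in \mathcal A}|\partial ^\alpha f|^{1/(2-[\alpha ])}.
\end{equation}

If $\alpha \notin \mathcal A$, then $\partial ^\alpha f$ is bounded on $Q$,
because $a\in P^2$ and $1\le \rho _0\lesssim \nu$. If $\alpha \in \mathcal A$,
then $|\partial ^\alpha f(0)|\le 1$. By Taylor's formula every derivative of $f$
is therefore bounded on the convex set $Q\cap Q(X_0,1)$. Hence
$a\in S(\rho ^2,G)$ on $Q$, and \eqref{rhoQuot} gives $\rho \asymp \rho _0$ on
$Q\cap Q(X_0,r)$ for small $r$.

We extend $\rho$ by composing it with the nearest point projection onto $Q$,
which is a contraction in each coordinate. Then $G$ is slowly varying on
$\rr {2d}$. Moreover, $G_X^\sigma \ge \rho (X)^2G_X$ and
$G_{X'}\le \rho (X)^2G_X$. If $G_X(X-X')$ is not small, then
$\rho (X)^2\lesssim G_X^\sigma (X-X')$. Hence $G$ is strongly feasible.

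\emph{Step 2: controlled symbols on a small cube.} Let $X_0$ be within
$G_{k,\nu}$-distance $r/2$ from $\supp \chi$, with $r$ as in Definition
\ref{defBlock}. If $r_1$ is small, then $\theta =1$ and $\rho \asymp \rho _0$ on
$Q(X_0,2r_1)$. We now work on $Q_0=Q(X_0,r_1)$, with $\rho _0$ in place of
$\nu$. By Step 1 we still have $a\in P^2$, and symbols in $S^0$ remain in $S^0$.

Subunit symbols $q$ remain subunit. In fact, $q/\rho _0$ is bounded on $Q_0$.
Its normalized derivatives are bounded when $[\alpha ]\ge 1$ or some
$\alpha '_i\ge N$, and this covers all derivatives of high order. The remaining
ones are bounded by interpolation. Consequently the $\tau _i$ remain
controlled, and so are the $t$-derivatives of any controlled symbol.

By Glaeser's inequality, $\rho _0f$ and the first order derivatives of
$\rho _0f$ in the normalized $\tau$ and $Y$ variables are subunit. Hence
\begin{equation}\label{Controlled}
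\rho _0\partial ^\alpha f\in P^1\quad \text{is controlled when}\quad
\alpha \in \mathcal A,\ |\alpha ''|+|\alpha '''|\le 1.
\end{equation}

\emph{Step 3: non-degeneracy.} We claim that there are $C_1$ and $c_1>0$ such
that if $\rho _0>C_1\nu _*$, then $|\partial ^\alpha f(0)|\ge c_1$ for some
$\alpha \in \mathcal A$ with $|\alpha '''|\le 2$.

Otherwise there is a sequence of such functions $f$ for which
$\rho _0/\nu _*\to \infty$ and all these derivatives tend to zero. A subsequence
converges in $C^\infty$ to some $f_\infty \ge 0$. Since
$\partial _{t_i}^Nf=O(\rho _0^{-2})$, the limit is a polynomial of degree less
than $N$ in each $t_i$. It follows that $f_\infty$ and its $Y$-derivatives of
orders one and two vanish at all points $(t,0,0)$. Since $f_\infty \ge 0$, the
third order $Y$-derivatives vanish there too. Thus
$\partial ^\alpha f_\infty (0)=0$ for every $\alpha \in \mathcal A$. This
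contradicts \eqref{rhoQuot} at the origin, and the claim follows.

If $\rho _0\le C_1\nu _*$ for some $X_0$ as in Step 2, then (1) holds. From now
on we assume that this never happens. The pairs $(|\alpha ''|,|\alpha '''|)$ in
the claim are $(0,0)$, $(1,0)$, $(0,1)$, $(1,1)$ and $(0,2)$. Hence
\eqref{Controlled} provides a controlled $p\in P^1$ such that $p/\rho _0$, or
one of its normalized first order $Y$-derivatives, has modulus at least $c_1$
at $X_0$.

\emph{Step 4: a chart at $X_0$.} Let $c_2<r_1$ be a small constant. If
$|p(X_0)|\ge c_1\rho _0$ or $|\tau _0|\ge c_2\rho _0$, then $p$ or some $\tau _i$
has modulus $\gtrsim \rho _0$ on a smaller cube around $X_0$. This cube, with the
old coordinates, will carry a terminal block. This case always occurs when
$k=d$.

Otherwise $Q_0$ meets $\tau =0$, and we set $p_0(Y)=p(t_0,0,Y)$. If $c_2$ is
small enough, then the normalized gradient of $p_0/\rho _0$ at $Y_0$ has length
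at least $c_1/2$. Furthermore $p_0$ is controlled on $Q_0$. In fact, Taylor's
formula in one $t$ variable at a time expresses $p(t_0,\tau ,Y)$, modulo $S^0$,
as a combination of $t$-derivatives of $p$ with coefficients in $S^0$. Moreover
$$
p(t_0,\tau ,Y)-p_0(Y)=\sum _i\tau _i\int _0^1
(\partial _{\tau _i}p)(t_0,s\tau ,Y)\, ds,
$$
and the integrals belong to $S^0$.

By Darboux's theorem \cite[Theorem 21.1.6]{Ho}, there is a symplectic change
$\varkappa$ of the normalized $Y$ variables, fixing the origin, to variables
$(z_1,\zeta _1,Z')$ in which $p_0/\rho _0=p_0(Y_0)/\rho _0+\zeta _1$. The
construction only involves flows of vector fields with bounded derivatives.
Hence the size of the domain and the derivatives of $\varkappa ^{\pm 1}$ have
uniform bounds. We keep $t_1,\dots ,t_k,\tau _1,\dots ,\tau _k$, and set
$$
t_{k+1}=Hz_1,\qquad \tau _{k+1}=p_0,\qquad Y'=(\rho _0H)^{1/2}Z'.
$$
These are symplectic coordinates. As the new set we take the part of $Q_0$ where
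$(z_1,\zeta _1,Z')$ lies in a small fixed cube.

A symbol in $S(\rho _0^s,G_{k,\rho _0})$ belongs to
$S(\rho _0^s,G_{k+1,\rho _0})$ in the new coordinates, and each
$t_{k+1}$-derivative gains a factor $H^{-1}$. Since $\rho _0^2\lesssim H^N$, the
classes $P^s$, $s\le 2$, of rank $k$ are contained in those of rank $k+1$.
Poisson brackets are preserved. Hence (1) and (3) in Definition \ref{defBlock}
hold with rank $k+1$ and size $\rho _0$.

\emph{Step 5: the covering.} In both cases the new set lies in $Q_0$ and
contains $Q(X_0,4r_2)$, for some fixed $r_2>0$. We take $r_2$ so small that
Lemma \ref{lemEgorov} applies to symbols supported in $Q(X_0,3r_2)$.

Choose a partition of unity $\{ \phi _\gamma \}$ for $G$ as in Subsection
\ref{subsec1.1}. It can be arranged that
$\supp \phi _\gamma \subseteq Q(X_\gamma ,r_2)$, and that the cubes
$Q(X_\gamma ,r_1)$ can be sorted into $N_1$ families of disjoint cubes. Keep the
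$\gamma$ for which $\chi _\gamma =\chi \phi _\gamma \neq 0$, and apply Step 4 at
$X_\gamma$ to obtain $Q_\gamma$. Set $\nu _\gamma =\rho (X_\gamma )$, and let
$\theta _\gamma$ be a cutoff which equals one on $Q(X_\gamma ,2r_2)$ and is
supported in $Q(X_\gamma ,3r_2)$. Then (a) and (b) hold. The change of
coordinates is a map as in Lemma \ref{lemEgorov}, composed with affine
symplectic maps. This gives (c).
\end{proof}

\section{Lower bounds and widths of sublevel sets}\label{sec3}

In this section we prove the estimate from which the other results follow.

Let $g$ be strongly feasible and let $r_0$ be small. By Subsection
\ref{subsec1.1} there is a partition of unity $\{ \chi _j\}$, supported in balls
of radius $r_0$ with centers $X_j$, such that the concentric balls $U_j$ of
radius $8dr_0$ can be sorted into $N_0$ families of disjoint balls. Let
$\theta _j\in S(1,g)$, $0\le \theta _j\le 1$, be equal to one in the ball of
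radius $2r_0$ and supported in the ball of radius $3r_0$. For a set $J$ of
indices we put
$$
\chi _J=\sum _{j\in J}\chi _j\quad \text{and}\quad U_J=\bigcup _{j\in J}U_j.
$$

\begin{thm}\label{thmCore}
Let $0<\ep \le 1$, and let $a\ge 0$ satisfy the estimates of $S(h^{-2+\ep},g)$
on $U_J$. Then there is a constant $C_0$, and for every $R\ge 1$ a constant
$A\ge R$, such that the following is true when $h\le 1/A$ on $U_J$:
\begin{enumerate}
\item if $j\in J$ and $w(\sets {X\in U_j}{a(X)<A})\le R$, then
$$
(\theta _ja-R\chi _j)^w\ge -C_0;
$$

\item if $(\theta _j^2(a-A))^w\ge -1$ for every $j\in J$, then
$$
w(\sets X{\chi _J(X)=1,\ a(X)<1})\le 1/R.
$$
\end{enumerate}
Here $C_0$ and $A$ depend on $a$, $J$ and $g$ only through the semi-norm bounds
and the structure constants.
\end{thm}

We first attach a tree of blocks to each $j\in J$. There are affine symplectic
coordinates, centered at $X_j$, in which
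$$
g_{X_j}=\sum _i\lambda _i^{-1}(dx_i^2+d\xi _i^2),\qquad
\lambda _i\ge \lambda =1/h(X_j).
$$
Set $H=\lambda ^{\ep /2}$ and $\nu =\lambda ^{1-\ep /2}$, and fix $N\ge 4/\ep$.
Then $g_{X_j}\le G_{0,\nu}$. Hence the set
$\{ |x_i|,|\xi _i|\le 4r_0\lambda _i^{1/2}\} \subseteq U_j$, together with
$\chi _j$ and $\theta _j$, is a block of rank $0$ and size $\nu$. We call it the
\emph{root}.

Let $\nu _*\ge 1$ be a threshold, and suppose that $h\le \nu _*^{-2}$ on $U_J$.
Then $\nu \ge \nu _*$. We apply Proposition \ref{propDecomp} to the root, then to
the non-terminal blocks which it produces, and so on. The rank increases at each
step, so the process ends after at most $d+1$ generations. All constants are
therefore uniform, and we take the same $C_1$ throughout.

The index $j$ is called \emph{low} if alternative (1) occurs somewhere in its
tree, and \emph{high} otherwise. The next three lemmas describe the two cases.

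\begin{lemma}\label{lemLow}
There are constants $c>0$ and $A_0\ge 1$ such that the following is true when
$j$ is low, $\nu _*$ is large and $A=A_0\nu _*^2$:
\begin{enumerate}
\item $w(\sets {X\in U_j}{a(X)<A})\ge c\nu _*$;

\item the inequality $(\theta _j^2(a-A))^w\ge -1$ is false.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_0$ be as in Proposition \ref{propDecomp} (1), and let
$\rho _0=\rho (X_0)$. On $Q(X_0,r_1)$ we have $a\le \rho ^2\lesssim \nu _*^2$, and
we fix $A_0$ such that $a\le A/2$ there. This cube is a product of rectangles
with areas at least $4r_1^2\nu _*$. Since the coordinates of all blocks are
symplectic, (1) follows.

Suppose that the inequality in (2) is true. Let $(Q,\chi ,\theta )$ be a block for
which $\theta ^2(a-A)$ is semi-bounded. This symbol belongs to $S(\rho ^2,G)$,
since $A\le A_0\rho ^2$. By Lemma \ref{lemLoc} and (c) in Proposition
\ref{propDecomp}, $\theta _\gamma ^2(a-A)$ is semi-bounded for each block
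$Q_\gamma$ in the next generation. In this way we pass from the root to the
block which contains $X_0$. One more application of Lemma \ref{lemLoc} shows
that $e=\theta _0^2(a-A)$ is semi-bounded, where $\theta _0$ is a cutoff in
$Q(X_0,r_1)$ with $\theta _0(X_0)=1$.

After the symplectic scaling
$(t,\tau )\mapsto (\rho _0^{1/2}t,\rho _0^{-1/2}\tau )$, the second order
derivatives of $e$ are $O(\rho _0)$. Testing on the Gaussian coherent state at
$X_0$ gives
$$
-C\le e(X_0)+C\rho _0\le -A_0\nu _*^2/2+CC_1\nu _*.
$$
This is impossible for large $\nu _*$.
\end{proof}

\begin{lemma}\label{lemHighOp}
There are constants $c,\delta \in (0,1]$ such that
$\theta _ja-c\nu _*^\delta \chi _j$ is semi-bounded when $j$ is high.
\end{lemma}

\begin{proof}
We prove the corresponding assertion for every block in the tree, by descending
induction over the generations. By \eqref{FP}, $c$ and $\delta$ may be decreased
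at each step.

First let the block be terminal, with $p_1,\dots ,p_M$ as in \eqref{List}. Here
we use Kohn's argument \cite{Ko}. Let $\vartheta \in S^0$ be supported where
$\theta =1$, and equal to one near $\supp \chi$. Replace every subunit symbol $q$
which is used in \eqref{List} by $\vartheta q$. The new $p_n$ are globally
defined, and they are unchanged near $\supp \chi$. Set
$$
\nm u*^2=((\theta a)^wu,u)+C\Vert u\Vert ^2,
$$
with $C$ so large that $\nm u*\ge \Vert u\Vert$. Since
$(\vartheta q)^2\lesssim 1+\theta a$, \eqref{Calculus} and \eqref{FP} give
$\Vert (\vartheta q)^wu\Vert \lesssim \nm u*$. We claim that
\begin{equation}\label{Kohn}
\Vert p_n^wu\Vert \lesssim \nu ^{1-\delta _n}\nm u*,\qquad \delta _n=2^{1-n}.
\end{equation}

It suffices to consider $p_n=\{ \vartheta q,p_l\}$ with $l<n$. Let $P=p_n^w$,
$P'=p_l^w$ and $Z=(\vartheta q)^w$. Then $\Vert P-i[Z,P']\Vert \lesssim 1/\nu$,
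and the norms of $P$, $[P,Z]$ and $[P,P']$ are $O(\nu )$. Hence
\begin{align*}
\Vert Pu\Vert ^2&\le |(P'u,ZPu)|+|(Zu,P'Pu)|+C\Vert u\Vert ^2
\\
&\lesssim \nu (\Vert Zu\Vert +\Vert u\Vert )(\Vert P'u\Vert +\Vert u\Vert )
\lesssim \nu ^{2-\delta _l}\nm u*^2,
\end{align*}
and \eqref{Kohn} follows by induction. Since $\nu ^2\chi \lesssim \sum p_n^2$,
another application of \eqref{FP} gives
$$
\nu ^2(\chi ^wu,u)\lesssim \sum _n\Vert p_n^wu\Vert ^2+\Vert u\Vert ^2
\lesssim \nu ^{2-2\delta _M}\nm u*^2.
$$
Since $\nu \ge \nu _*$, this proves the assertion for terminal blocks.

Next let the block be non-terminal, and suppose that the symbols
$e_\gamma =\theta _\gamma a-c\nu _*^\delta \chi _\gamma$ of the next generation
are semi-bounded. They belong to $S(\rho ^2,G)$, and by (c) they are
semi-bounded in the coordinates of $Q$. Apply Lemma \ref{lemLoc} with cutoffs
$\psi _\gamma$ which equal one on $\supp \theta _\gamma$. It shows that
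$\sum e_\gamma$ is semi-bounded. We have
$$
N_1\theta a-c\nu _*^\delta \chi \ge \sum _\gamma e_\gamma ,
$$
and the result follows from \eqref{FP} for the metric $G$.
\end{proof}

The following lemma is the symplectic counterpart of Lemma \ref{lemHighOp}.

\begin{lemma}\label{lemHighWidth}
Let $R\ge 1$. If $\nu _*$ is large enough, depending on $R$, and every $j\in J$
is high, then
$$
w(\sets X{\chi _J(X)=1,\ a(X)<1})\le 1/R.
$$
\end{lemma}

\begin{proof}
Fix $\phi \in C^\infty (\mathbf R)$ with values in $[0,1]$, such that $\phi =1$
on $(-\infty ,1]$ and $\phi =0$ on $[2,\infty )$. By a \emph{packet} we mean a
finite family of pairwise disjoint blocks from the same generation of the trees.
To a packet we attach the function $F=\sum \phi (a)\chi$ on the original phase
space, where the sum is taken over its blocks. Let $\delta >0$ be small. We
shall prove that
\begin{equation}\label{PacketEst}
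\spi (sF)\lesssim \delta +s^2,\qquad 0<s\le 1,
\end{equation}
when $\nu _*$ is large enough depending on $\delta$. The implied constant is
independent of $\delta$, $\nu _*$ and the number of blocks.

\emph{Step 1: packets of terminal blocks.} In each block choose
$p_1,\dots ,p_M$ as in \eqref{List}. We may assume that $c_0\le 1$. Define
$$
\eta _M=c_0/2\quad \text{and}\quad \eta _{n-1}=\delta ^2\eta _n^2,\qquad
n=M,\dots ,2.
$$
In a block of size $\nu$ we set $\zeta _n=\phi (p_n^2/(\eta _n\nu )^2)$. Then we
define
$$
F_0=F,\qquad F_n=F_{n-1}\zeta _n,\qquad F_n'=F_{n-1}(1-\zeta _n)
$$
in all blocks simultaneously. By \eqref{List} we have $F_M=0$. On $\supp F_n'$,
\begin{equation}\label{SuppCond}
a\le 2,\qquad |p_n|\ge \eta _n\nu ,\qquad |p_l|\le 2\eta _{n-1}\nu \quad
\text{when }l<n.
\end{equation}
Subunit symbols are bounded by a constant $C_2$ where $a\le 2$. We require that
$\eta _1\nu _*>C_2+1$. Then $F_n'=0$ in every block where $p_n$ is subunit. In
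particular $F_1'=0$.

In the other blocks we have $p_n=\{ q,p_l\}$, with $q$ subunit and $l<n$. The
Hamilton field of $q$ has bounded length for $G_{k,\nu}$. Let
$T=10\eta _{n-1}/\eta _n=10\delta ^2\eta _n$. If $\delta$ is small, then the
trajectories of $q$ from $\supp F_n'$ stay in the interior of $\{ \theta =1\}$
during time $T$. Along them $q$ is constant, and $p_l$ changes by at least
$$
T\eta _n\nu -CT^2\nu \ge 5\eta _{n-1}\nu .
$$
By \eqref{SuppCond}, the flow of $q$ displaces $\supp F_n'$ in this block.

Let $\beta$ be a fixed bounded smooth function with $\beta (y)=y$ for
$|y|\le 2C_2$. On these trajectories, the time-one map of $T\theta \beta (q)$
agrees with the time $T$ map of $q$. Let $K$ be the sum of these Hamiltonians
over the blocks. Their supports are disjoint, so $\max |K|\lesssim T$, and
$\fy _K$ displaces all of $\supp F_n'$. By (C3),
\begin{equation}\label{Displace}
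\spi (yF_n')\lesssim \delta ^2\eta _n\quad \text{for every }y>0.
\end{equation}

Next we estimate the brackets. Glaeser's inequality gives
$|a|_1\lesssim \nu a^{1/2}$ on $\supp \chi$, so $|\phi (a)|_1\lesssim \nu$ there.
We also have $|\chi |_1\lesssim 1$ and
$|\zeta _l|_1\lesssim 1/\eta _l\le \nu$. Hence $|F_{n-1}|_1\lesssim \nu$. Since
Planck's function is at most $1/\nu$, we get
$$
|\{ F_n,F_n'\} |=|F_{n-1}\{ F_{n-1},\zeta _n\} |\lesssim 1/\eta _n.
$$
Apply Lemma \ref{lemSum} to $sF_n$ and $sF_n'$, with an integer
$L\asymp 1/(\delta \eta _n)$. By \eqref{Displace} we obtain
$$
\spi (sF_{n-1})\le \spi (sF_n)+CL\delta ^2\eta _n+\frac C{L\eta _n}
\le \spi (sF_n)+C'\delta .
$$
Summation over $n$ gives $\spi (sF)\lesssim \delta$.

\emph{Step 2: general packets.} We use descending induction over the
generations. By Lemma \ref{lemSum} and Step 1 we may remove the terminal blocks
from the packet. Each remaining block satisfies (2) in Proposition
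\ref{propDecomp}. Hence $F=F^1+\dots +F^{N_1}$, where each $F^i$ is attached to a
packet of the next generation.

Let $\chi _\gamma$ and $\chi _{\gamma '}$ come from the same block. For the
metric $G$ of that block we have $|\chi _\gamma |_1\lesssim 1$, and
$|a|_1\lesssim \rho a^{1/2}$ on $\supp \chi$. Therefore
$$
|\{ \chi _\gamma ,\chi _{\gamma '}\} |\lesssim 1/\rho
\quad \text{and}\quad |\{ \phi (a),\chi _\gamma \} |\lesssim 1.
$$
Terms which come from different blocks of the packet have disjoint supports. It
follows that $|\{ F^i,F^{i'}\} |\lesssim 1$. Lemma \ref{lemSum} with $n=1$ now
gives
$$
\spi (sF)\le \sum _i\spi (sF^i)+Cs^2,
$$
and \eqref{PacketEst} follows.

\emph{Step 3: conclusion.} Let $J'\subseteq J$ be finite. Then
$F=\phi (a)\chi _{J'}$ is a sum of $N_0$ functions attached to packets of roots.
The argument in Step 2, with $g$ in place of $G$, gives
$\spi (sF)\le C(\delta +s^2)$. Choose $s\le 1/R$ such that $Cs<1/2$, and then
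$\delta$ such that $C\delta <s/2$. Then $\spi (sF)<s$.

If the width in the lemma were larger than $s$, then the set would contain a
compact embedded ball of capacity larger than $s$. For a suitable $J'$ we would
have $F=1$ on this ball. This contradicts (C4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmCore}]
Choose $\nu _*$ so large that Lemmas \ref{lemLow} and \ref{lemHighWidth} apply,
that $c\nu _*>R$ in Lemma \ref{lemLow}, and that $c\nu _*^\delta \ge R$ in Lemma
\ref{lemHighOp}. Set $A=A_0\nu _*^2$. Then $h\le 1/A$ implies
$h\le \nu _*^{-2}$, so the trees are defined.

Under the hypothesis in (1), $j$ is high by Lemma \ref{lemLow} (1). The
conclusion follows from Lemma \ref{lemHighOp} and \eqref{FP}, with a constant
which is independent of $\nu _*$. Under the hypothesis in (2), every $j\in J$ is
high by Lemma \ref{lemLow} (2), and Lemma \ref{lemHighWidth} applies.
\end{proof}

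\section{Continuity, compactness and Schatten-von Neumann
properties}\label{sec4}

In this section $g$ is strongly feasible and $0\le b\in S(h^{-2},g)$. We fix
$C_b$ such that $b^w+C_b\ge 1$, and let $\mascH _b\subseteq L^2$ be the
completion of $\mascS$ under the norm $((b^w+C_b)u,u)^{1/2}$.

Let $m$ be a weight such that
\begin{equation}\label{WeightCond}
h^{-\ep}\lesssim m\lesssim h^{-2}\quad \text{for some }\ep \in (0,1].
\end{equation}
After passing to an equivalent weight we may assume that $m\in S(m,g)$. By
\eqref{Calculus} we have
$\Vert (m^{1/2})^wu\Vert ^2=(m^wu,u)+O(\Vert u\Vert ^2)$. Hence $\mascH _m$ is the
Sobolev space $H(m^{1/2},g)$ of \cite{BoCh}. We set
$$
\omega (c)=\lim _{\Lambda \to \infty}
w\big (\sets X{b(X)<cm(X),\ h(X)<1/\Lambda}\big )\in [0,\infty ],\qquad c>0.
$$
The limit exists by monotonicity.

\begin{thm}\label{thmContComp}
Let $g$, $b$ and $m$ be as above. Then the following conditions are equivalent:
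\begin{enumerate}
\item $\mascH _b$ is continuously embedded in $H(m^{1/2},g)$;

\item $\omega (c)<\infty$ for some $c>0$;

\item $\omega (c)\to 0$ as $c\to 0$.
\end{enumerate}
If in addition $h$ tends to zero at infinity, then the following conditions are
equivalent:
\begin{enumerate}
\item[(4)] $\mascH _b$ is compactly embedded in $H(m^{1/2},g)$;

\item[(5)] $\omega$ is bounded;

\item[(6)] $\omega (c)=0$ for every $c>0$.
\end{enumerate}
\end{thm}

\begin{proof}
Call $c>0$ \emph{admissible} if $(b-cm)^w$ is bounded from below. We shall prove
that for every large $R$ there is a constant $A$, independent of $c$, such that
\begin{align}
\omega (Ac)<R\quad &\Longrightarrow \quad c\text{ is admissible},\label{Impl1}
\\
Ac\text{ is admissible}\quad &\Longrightarrow \quad \omega (c)\le 1/R.
\label{Impl2}
\end{align}

Let $a=b/(cm)$ and $J=\sets j{h(X_j)\le 1/\Lambda}$. On $U_J$, the $k$th
semi-norm of $a$ in $S(h^{-2+\ep /2},g)$ is at most
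$C_kc^{-1}\Lambda ^{-\ep /2}$. This is at most $C_k$ when $\Lambda$ is large
depending on $c$. Hence Theorem \ref{thmCore} applies for large $\Lambda$, with
$C_0$ and $A$ independent of $c$. We take $R\ge (C_0+1)N_0$.

Suppose that $\omega (Ac)<R$. For large $\Lambda$, Theorem \ref{thmCore} (1)
gives $(\theta _ja-R\chi _j+C_0)^w\ge 0$ for $j\in J$. These symbols belong to
$S(h^{-2}/m,g)$. Let $\vartheta _j\in S(1,g)$ be cutoffs in $U_j$, with values in
$[0,1]$, which equal one on $\supp \theta _j$. By Lemma \ref{lemLoc} with
$\psi _j=m^{1/2}\vartheta _j$, the symbol
$$
\sum _{j\in J}m(\theta _ja-R\chi _j+C_0\vartheta _j^2)
$$
is semi-bounded. Since $m$ is bounded where $\chi _J\neq 1$, this symbol is at
most
$$
N_0b/c-(R-C_0N_0)m+C\le (N_0/c)(b-cm)+C.
$$
Now \eqref{Impl1} follows from \eqref{FP}.

Suppose instead that $Ac$ is admissible. Apply Lemma \ref{lemLoc} to $b-Acm$ and
the single function $\theta _j(m(X_j)/m)^{1/2}\in S(1,g)$, and divide by
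$cm(X_j)$. This gives
$$
(\theta _j^2(a-A))^w\ge -\frac C{cm(X_j)},
$$
with $C$ independent of $j$. The right-hand side is at least $-1$ for $j\in J$
when $\Lambda$ is large. Since $\chi _J=1$ where $h$ is small enough,
\eqref{Impl2} follows from Theorem \ref{thmCore} (2).

Condition (1) means that some $c$ is admissible. Hence \eqref{Impl2} shows that
(1) implies (3), and \eqref{Impl1} shows that (2) implies (1). Evidently (3)
implies (2).

Finally assume that $h$ tends to zero at infinity. Then $H(m^{1/2},g)$ is
compactly embedded in $L^2$ (cf. \cite{BoCh} and \cite[Theorem 18.6.6]{Ho}). By
Ehrling's lemma and its converse, (4) therefore holds if and only if for every
$\eta >0$ there is a constant $C_\eta$ such that
$$
\nm u{\mascH _m}\le \eta \nm u{\mascH _b}+C_\eta \Vert u\Vert .
$$
This means that every $c$ is admissible. Hence (4) implies (6) by
\eqref{Impl2}, and (5) implies (4) by \eqref{Impl1}. Since (6) implies (5), the
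proof is complete.
\end{proof}

The choice $g=|dx|^2+\eabs \xi ^{-2}|d\xi |^2$ and $m=\eabs \xi ^{2\delta}$ gives
the following result.

\begin{cor}
Let $0\le b\in S^2_{1,0}$ and $0<\delta \le 1$. Then \eqref{Subell} holds for
some $C$, if and only if \eqref{SubellCond} holds.
\end{cor}

Next we consider Schatten-von Neumann properties. It is proved in \cite{To} that
if $0<p\le \infty$, $e\in S(m_0,g)$ and $m_0m_2/m_1\in L^p$, then $e^w$ is of
class $\mascI _p$ from $H(m_1,g)$ to $H(m_2,g)$. Theorem \ref{thmContComp}
carries this over to the degenerate spaces $\mascH _b$.

\begin{cor}\label{corSchatten}
Let $p\in (0,\infty ]$, and suppose that $\omega (c)<\infty$ for some $c>0$.
Then the following is true:
\begin{enumerate}
\item if $m_0m^{-1/2}\in L^p$ and $e\in S(m_0,g)$, then
$e^w\in \mascI _p(\mascH _b,L^2)$;

\item if $1/m\in L^p$, then the inverse of the Friedrichs extension of $b^w+C_b$
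belongs to $\mascI _p$.
\end{enumerate}
\end{cor}

\begin{proof}
The assertion (1) follows by factoring $e^w$ through $H(m^{1/2},g)$. In (2), the
embedding $\iota$ of $\mascH _b$ into $L^2$ belongs to $\mascI _{2p}$ by (1), and
the inverse equals $\iota \circ \iota ^*$.
\end{proof}

\section{Applications to semi-classical operators}\label{sec5}

Here $b\ge 0$ belongs to $C_b^\infty (\rr {2d})$, the set of smooth functions
which are bounded together with all derivatives. We recall that $\mu _b$ and
$E_b$ are given by \eqref{muE}.

\begin{thm}\label{thmSemi}
Let $0<\ep \le 1$ and $r>0$. Then
$$
|\mu _b(\hbar )|+\hbar ^{2-\ep}\asymp E_b(r\hbar )+\hbar ^{2-\ep},\qquad
0<\hbar \le 1,
$$
uniformly when $b\ge 0$ stays in a bounded subset of $C_b^\infty (\rr {2d})$.
\end{thm}

\begin{proof}
Both sides are bounded, so it suffices to consider small $\hbar$. By \eqref{FP}
we have $\mu _b(\hbar )\ge -C\hbar ^2$. Let $E\ge \hbar ^{2-\ep}$, and set
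$$
g=\hbar |dX|^2\quad \text{and}\quad a(X)=b(\hbar ^{1/2}X)/E.
$$
Then $h=\hbar$, and $a\in S(h^{-2+\ep},g)$ uniformly. The operator $Ea^w$ is
unitarily equivalent to $b^w(x,\hbar D)$, and
$w(\{ a<s\} )=\hbar ^{-1}w(\{ b<sE\} )$. We apply Theorem \ref{thmCore} with $J$
equal to the set of all indices and $R\ge \max (r,1/r)$.

Suppose that $AE<E_b(r\hbar )$. Then $w(\{ a<A\} )\le R$. By Theorem
\ref{thmCore} (1), Lemma \ref{lemLoc} and \eqref{FP} we get
$(N_0a-R)^w\ge -C$. Here $C$ is independent of $R$, since $R\le 1/\hbar$. If we
choose $R\ge C+N_0$, then $\mu _b(\hbar )\ge E$. Consequently
$$
E_b(r\hbar )\le A\max (\mu _b(\hbar ),\hbar ^{2-\ep}).
$$

Suppose instead that $\mu _b(\hbar )\ge AE$. Then $(a-A)^w\ge 0$, and
$$
\theta _j\# (a-A)\# \theta _j-\theta _j^2(a-A)\in S(\hbar ^\ep +A\hbar ^2,g).
$$
Hence the hypothesis in Theorem \ref{thmCore} (2) is fulfilled for small
$\hbar$. It follows that $w(\{ b<E\} )\le r\hbar$, and so $E_b(r\hbar )\ge E$.
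This gives
$$
\mu _b(\hbar )\le A\max (E_b(r\hbar ),\hbar ^{2-\ep}),
$$
and the result follows.
\end{proof}

Since the Gromov width is monotone under symplectic embeddings, we obtain the
following comparison. No quantization of the map $\Phi$ is involved.

\begin{cor}\label{corInv}
Let $b_1,b_2\ge 0$ belong to a bounded subset of $C_b^\infty (\rr {2d})$, and let
$0<\ep \le 1$. If $b_2\circ \Phi \le b_1$ for some symplectic embedding $\Phi$ of
$\rr {2d}$ into itself, then
$$
\mu _{b_2}(\hbar )\le C(|\mu _{b_1}(\hbar )|+\hbar ^{2-\ep}),\qquad
0<\hbar \le 1,
$$
where $C$ is independent of $\Phi$.
\end{cor}

\begin{rem}
If $b=y/(1+y)$ with $y=x_1^2+\xi _1^2$, then $\mu _b(\hbar )\asymp \hbar$ for
small $\hbar$. In this case Theorem \ref{thmSemi} asserts that a cylinder has
finite Gromov width. Hence some input from symplectic rigidity is unavoidable in
its proof.
\end{rem}

Finally we show that the exponent $2-\ep$ cannot be replaced by $2$.

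\begin{prop}\label{propSharp}
Let $d\ge 2$. Then there is a non-negative $b\in C_b^\infty (\rr {2d})$ such that
$0\le \mu _b(\hbar )\lesssim \hbar ^2$, while $E_b(r\hbar )/\hbar ^2\to \infty$ as
$\hbar \to 0$, for every $r>0$.
\end{prop}

\begin{proof}
Points have zero $H^1$ capacity when $d\ge 2$. Hence there are a
$\mathbf Z^d$-periodic open set $O$ which contains all points with dyadic
rational coordinates, and a non-zero $u\in H^1(\rr d)$ which vanishes almost
everywhere on $O$. Let $V\ge 0$ be smooth, periodic and positive exactly on $O$,
and set
$$
b(x,\xi )=\frac {|\xi |^2}{1+|\xi |^2}+V(x).
$$
Then $0\le \mu _b(\hbar )\le \hbar ^2\Vert \nabla u\Vert ^2/\Vert u\Vert ^2$.

Fix $n\ge 1$. There is a number $\eta >0$ such that for small $E$, every $x$ with
$V(x)<E$ has some coordinate at distance more than $\eta$ from
$2^{-n}\mathbf Z$. Let $f$ be a smoothed saw-tooth function on $\mathbf R$, with
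$0\le f\le 2^{-n}$, and $|f'|=1$ outside the $\eta$-neighbourhood of
$2^{-n}\mathbf Z$. On $\{ b<E\}$ we have $|\xi |^2<2E$. The time-one map of
$3E^{1/2}\sum _if(x_i)$ changes $\xi$ by at least $3E^{1/2}$ there, and so it
displaces this set.

For a compact ball in $\{ b<E\}$ we may cut off the Hamiltonian without
increasing its maximum. Hence (C3) and (C4) give
$w(\{ b<E\} )\le 6d\, 2^{-n}E^{1/2}$ for small $E$. Since $n$ is arbitrary,
$w(\{ b<E\} )=o(E^{1/2})$ as $E\to 0$, and the result follows.
\end{proof}

\end{document}
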